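\documentclass[aps,prd,10pt,notitlepage,nofootinbib]{revtex4-1}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{\Large \bf Meanders as odd bipolar orientations:\\ reflection positivity and an exactly solvable family}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent Meander numbers are sums of large $N$ Gaussian expectation values of tensor invariants. They are hard to study because connectedness of the road is a global constraint. We show that this constraint can be made local: meanders with $2n$ crossings are in bijection with plane bipolar orientations with $2n-1$ edges whose in-degrees, out-degrees and face sides are all odd. In this form the meander model is reflection positive, for a reflection which exchanges the road and the river. We deduce that a river made of any number $k\geq2$ of half-lines from one point has the same growth constant $R$ as a straight river, and that $R>12$. The previous lower bound was $11.380$ and the numerical value is $12.26$. We also solve exactly the Sturm meanders of Morse index at most three. Their critical exponent $3.775\ldots$ is irrational, so their generating function is not D-finite.
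\end{abstract}

\maketitle

\section*{Introduction}

Gaussian random tensors lead to an old counting problem. Bonzom and Combes \cite{BC} attached an invariant $P_\sigma$ of a rank four tensor to each permutation $\sigma\in\mathfrak S_n$. They showed that its normalized large $N$ expectation value $\langle P_\sigma\rangle$ counts certain meandric systems, which have as many loops as $\sigma$ has cycles. In particular,
\be \label{BC}
\sum_{\sigma\ \text{an $n$-cycle}}\langle P_\sigma\rangle=M_n
\ee
is the number of \emph{meanders} of order $n$, that is, of closed self-avoiding roads crossing a river $2n$ times. They ended by asking how far such ideas can be pushed in meander theory.

Little has been proved about $M_n$. The limit $R=\lim M_n^{1/n}$ exists, and it is also the limit of $M_{n+1}/M_n$ \cite{Argunov}. Albert and Paterson \cite{AP} proved $11.380\leq R\leq12.901$, and the upper bound was recently lowered to $12.806$ \cite{CDDV}. Numerically $R\approx12.263$ \cite{Jensen}. Di Francesco, Golinelli and Guitter \cite{DGG} predict $M_n\sim CR^nn^{-(29+\sqrt{145})/12}$, from a conformal field theory with central charge $-4$. They also predict that $R$ does not depend on the shape of the river. Exact asymptotics are known for special families, such as meanders with a fixed number of minimal arches \cite{DGZZ} or with one shallow side \cite{GNP}.

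The obstacle is the requirement of a single road and a single river. Matrix models impose it by sending the number of matrices to zero \cite{LZ,ArchStat}. This destroys the positivity properties on which many rigorous methods rely. Here we remove the global constraint, and we recover positivity.
\begin{itemize}
\item In Section \ref{sec:Bijection} we prove that meanders of order $n$ are in bijection with \emph{odd} plane bipolar orientations with $2n-1$ edges (Theorem \ref{thm:Bijection}). Connectedness is replaced by parity conditions at the vertices and faces.
\item In Section \ref{sec:RP} we prove that the model is \emph{reflection positive} (Theorem \ref{thm:RP}). The mirrors are random curves which pass diagonally through the crossings, and the reflection exchanges the road with the river.
\item In Section \ref{sec:Arms} we use such mirrors to prove that the growth constant is still $R$ for a river made of $k\geq2$ half-lines with a common origin (Theorem \ref{thm:Arms}). The content of this statement lies in odd $k$, where no local surgery turns the river into a single line.
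\item Section \ref{sec:Applications} contains two explicit calculations. Positivity gives a variational bound which yields $R>12$ (Theorem \ref{thm:12}). The bijection gives the exact enumeration of the Sturm meanders of index at most three, which have an irrational exponent (Theorem \ref{thm:Sturm}).
\end{itemize}

Bipolar orientations have been related to subfamilies of meanders before. Fiedler and Rocha used them for Sturm meanders of index at most two \cite{FRplanar}. Monotone meanders are counted by the Baxter numbers, as are bipolar orientations \cite{FusySlides,BGS}. Our bijection rests on the classical correspondence between bipolar orientations and $2$-orientations \cite{FOR,FFNO}. To our knowledge, the parity characterization of \emph{all} meanders and the positivity are new. We do not determine $R$ or the meander exponent.

\emph{Notation.} An infinite symmetric matrix is called positive if all its finite principal submatrices are positive semidefinite. For a bit $a$ we write $\bar a=1-a$.

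\section{Meanders labeled by bipolar orientations} \label{sec:Bijection}

\subsection{Meanders and ownership}

We view a meander of order $n$ as two simple closed curves on the oriented sphere, the river and the road, which cross $2n$ times. One river edge is marked and oriented. This is a $4$-regular map. Its edges have two \emph{colors}, river and road, which alternate around every crossing and around every face.

The origin of the marked edge is the \emph{root crossing}. Let $S$ be the face on the right of the marked edge, and $N$ the face opposite to $S$ at the root crossing. We call $S$ and $N$ the \emph{poles}. Each of the two curves separates them. If the root crossing is sent to infinity, the river becomes a horizontal line with crossings $1,\dotsc,2n-1$, and the marked edge ends at $1$.

\begin{definition}
{\rm (Ownership).} An ownership on a map assigns each edge to one of its two sides. The face on that side owns the edge.
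\end{definition}

\begin{lemma} \label{lemma:Own}
A meander has a unique ownership in which the poles own nothing and every other face owns one edge of each color.
\end{lemma}

{\bf Proof.} On each side of the river the road edges are disjoint chords. Hence the faces on that side, joined across road edges, form a tree, and this tree contains exactly one pole. There is only one way to give each of its other faces one edge: each takes the edge leading towards the pole. The same argument applies to the river edges.
\qed

\subsection{The bijection}

A \emph{plane bipolar orientation} is a connected plane multigraph with an acyclic orientation having a unique source and a unique sink, both on the outer face. We use the following standard facts \cite{FOR,FFNO}. The incoming edges at a vertex are consecutive. Each inner face is bounded by two directed paths, its left and right \emph{sides}. The outer face is bounded by the left and right \emph{boundaries}. The dual map, with the outer face split in two, is again a bipolar orientation.

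\begin{definition}
{\rm (Odd orientations).} A plane bipolar orientation is odd if all its non-zero in-degrees and out-degrees are odd, and if all face sides and both boundaries have odd length.
\end{definition}

\begin{theorem} \label{thm:Bijection}
Meanders of order $n$ are in bijection with odd bipolar orientations with $2n-1$ edges. The edges correspond to the crossings other than the root.
\end{theorem}

For $n=2$ these orientations are the path of length three and the triple edge. For $n=3$ they are the path of length five, the quintuple edge, three paths with one edge tripled, and three triple edges with one edge cut in three. This gives $M_2=2$ and $M_3=8$.

\medskip

{\bf Proof.} Shade the faces of the meander like a checkerboard, with $S$ and $N$ shaded. Let $G$ be the map with a vertex in each shaded face and an edge through each crossing. Its root edge joins $S$ to $N$, and its corners are the edges of the meander. This is the usual bijection between rooted $4$-regular maps and rooted maps.

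Two faces of a meander share at most one edge. Indeed, if a closed curve crosses the meander at only two points, both have the same color by parity. The curve of the other color lies on one side of it. The opposite side then contains no crossing, so the two points lie on the same edge. Thus no vertex of $G$ meets a face in two corners, and $G$ is non-separable.

We use the following result \cite{FOR,FFNO}. Let $G$ be non-separable, with root edge $SN$. Given a bipolar orientation of $G$ from $S$ to $N$, assign a corner to its vertex if it lies between an incoming and an outgoing edge, and to its face otherwise. This is a bijection onto the assignments in which $S$ and $N$ receive no corner, while all faces and all other vertices receive two.

Lemma \ref{lemma:Own} therefore orients $G$. Colors alternate around a vertex, so its two owned corners have different colors exactly when its in-degree and out-degree are odd. The same holds for the two sides of a face. The poles have even degree. Deleting the root edge leaves an odd bipolar orientation.

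Conversely, add a root edge to an odd bipolar orientation. The resulting map $G$ is non-separable, and all its vertices and faces have even degree. Choose proper $2$-colorings $\chi$ of its vertices and of its faces, and color the corner $(v,f)$ by $\chi(v)+\chi(f)\bmod2$. Call river the color of the marked edge of the associated $4$-regular map. The colors alternate around its crossings and faces, so each color forms a family of disjoint simple closed curves. By oddness, every face other than $S$ and $N$ owns one edge of each color.

Consider a road curve. Each of its two sides contains an innermost disk bounded by a road curve. The river edges in such a disk are chords, so the disk contains more faces than river edges. One of these faces owns no river edge and must be a pole. Hence every road curve separates $S$ from $N$, and so it passes through the root crossing. There is thus a single road, and likewise a single river. The two constructions are mutually inverse by the uniqueness in Lemma \ref{lemma:Own}.
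\qed

\subsection{The winding number} \label{sec:Winding}

Walk around a face, keeping it on the right. Let $h$ increase by $1$ along a road edge which the face owns and along a river edge which it does not own. Let $h$ decrease by $1$ along its other edges. The two faces bordering an edge give the same rule, and the total change around each face is zero. So $h$ is a function on the crossings. We normalize it by $h(1)=0$, which gives the value $-1$ at the root.

In the horizontal picture, an arch is owned by the face which it encloses. For an arch with feet $i<j$ we therefore have $h(j)-h(i)=1$ above the river and $h(j)-h(i)=-1$ below it. Thus $h$ counts the clockwise half-turns of the road. It is the Morse index of \cite{FuscoRocha}.

\begin{lemma} \label{lemma:Center}
Each face of $G$, and each vertex of $G$ other than a pole, has a center $\zeta\in\mathbb Z+\frac12$ with the following property. On its two sides, or on its incoming and outgoing edges, the values of $h$ are, in some order,
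\be
\zeta-\tfrac12,\ \zeta-\tfrac32,\ \zeta-\tfrac12,\dotsc,\zeta-\tfrac12\qquad\text{and}\qquad \zeta+\tfrac12,\ \zeta+\tfrac32,\ \zeta+\tfrac12,\dotsc,\zeta+\tfrac12 .
\ee
Modulo $2$, vertices have center $\frac12$ and faces have center $\frac32$.
\end{lemma}

{\bf Proof.} Let $h$ go from $\zeta-\frac12$ to $\zeta+\frac12$ along the owned road edge. The increments then alternate $+1,-1$ until the owned river edge, and $-1,+1$ after it. This gives the two sequences. The mean of $h$ over an edge is $\zeta$ for its owner, and $\zeta\pm1$ for the other face. All edges around a pole have the same mean, and we let $\zeta-1$ denote it. Then adjacent faces of the meander have centers of opposite parity, and $S$ has center $\frac12$.
\qed

\section{Reflection positivity} \label{sec:RP}

\subsection{Diagrams}

To cut an odd orientation along a directed path, we record a parity at each end of each edge. A \emph{letter} is a pair of bits $(ab)$, with $a$ at the tail of the edge and $b$ at its head. For odd $\ell$, define words of length $\ell$ by
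\be
w_1(a,b)=(ab),\qquad w_\ell(a,b)=(a0)(00)^{\ell-2}(0b)\quad\text{for }\ell\geq3 .
\ee
A \emph{rule} is a pair $\bigl(w_\ell(a,b),w_k(\bar a,\bar b)\bigr)$ with $\ell$ and $k$ odd. Its weight is $t^{(\ell+k)/2}$, where $t>0$. The set of weighted rules is symmetric. The following objects are semigroup diagrams in the sense of \cite{GubaSapir}.

\begin{definition}
{\rm (Diagrams).} Let $u,v$ be non-empty words. A diagram from $u$ to $v$ is a plane bipolar orientation with a letter on each edge, such that the left and right boundaries spell $u$ and $v$, and the two sides of each inner face spell a rule. Its weight is the product of the weights of these rules. We denote by $W(u,v)$ the total weight of such diagrams.
\end{definition}

We also need an explicit matrix $E$. Its entry $E(u,v)$ is a sum over the factorizations $u=u_1\dotsb u_s$, $v=v_1\dotsb v_s$ in which each pair $(u_i,v_i)$ is either a pair of equal letters or a rule. A pair of equal letters contributes a factor $1$. A rule contributes minus its weight.

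\begin{lemma} \label{lemma:Finite}
If $t<R^{-1/2}$, then all entries of $W$ are finite.
\end{lemma}

{\bf Proof.} Consider a diagram from $(00)$ to $(00)$. At each vertex, the first bits of the outgoing edges alternate, and the leftmost and rightmost ones are $0$. The same holds for the second bits of the incoming edges. So the orientation is odd and determines the letters. With $2n-1$ edges its weight is $t^{2n-2}$. Theorem \ref{thm:Bijection} gives $W((00),(00))\leq\sum_nM_nt^{2n-2}<\infty$.

Write $u\sim v$ if there is a diagram from $u$ to $v$. This is an equivalence relation compatible with concatenation. We have $(ab)\sim(\bar a\bar b)$ and $(ab)\sim(\bar a0)(00)(0\bar b)$. Combining these moves, any letter is equivalent to a word of length three with a prescribed first letter. By induction on the length of $u$, there is a non-empty word $y$ with $uy\sim(00)$.

If $u\sim v$, fix a diagram from $(00)$ to $uy$ and one from $vy$ to $(00)$. Gluing them on both sides maps the diagrams from $u$ to $v$ injectively into the diagrams from $(00)$ to $(00)$. It multiplies their weights by a constant.
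\qed

\subsection{Positivity}

\begin{theorem} \label{thm:RP}
If $t<R^{-1/2}$, then the matrices $W$ and $E$ are positive.
\end{theorem}

Positivity of $W$ is a form of reflection positivity \cite{FILS}. A diagram has no preferred mirror, so we choose one at random.

\medskip

{\bf Proof.} Start at the source of a diagram and repeatedly follow a uniformly chosen outgoing edge. This gives a directed path to the sink, spelling some word $w$. The path cuts the diagram into a diagram $D$ from $u$ to $w$ and the mirror image of a diagram $D'$ from $v$ to $w$. Every such pair $(D,D')$ arises from exactly one diagram with a path.

Let $d_i(D)$ be the number of edges of $D$ which leave the $i$-th vertex of the path, not counting the path edge. The probability of the path is
\be \label{Hilbert}
\prod_{i=1}^{|w|}\frac1{1+d_i(D)+d_i(D')}=\int_{[0,1]^{|w|}}x^{d(D)}\,x^{d(D')}\,dx .
\ee
Let $f_u(w,x)$ be the weighted sum of $x^{d(D)}$ over the diagrams $D$ from $u$ to $w$. Since the probabilities add up to one,
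\be
W(u,v)=\sum_w\int_{[0,1]^{|w|}} f_u(w,x)\,f_v(w,x)\,dx .
\ee
So $W$ is a Gram matrix, with finite entries by Lemma \ref{lemma:Finite}.

Define $W_L$ and $E_L$ by allowing only the rules with $\ell,k\leq L$. The same proof shows that $W_L$ is positive. Each row of $E_L$ has finite support. We claim that $E_LW_L=1$, which is the inversion of Cartier and Foata \cite{CF,Viennot}. Indeed, $(E_LW_L)(u,v)$ counts diagrams from $u$ to $v$ together with a set of inner faces whose left sides lie in the left boundary, with a sign $-1$ for each chosen face. If a diagram has an inner face, then it has such a face, because the dual orientation is acyclic. Its terms therefore cancel.

For a finitely supported vector $\psi$ and large $L$, we conclude that
\be
\psi^{T}E\psi=\psi^{T}E_L\psi=(E_L\psi)^{T}\,W_L\,(E_L\psi)\geq0 .
\ee
\qed

\section{Rivers with several arms} \label{sec:Arms}

Let the river consist of $k$ labeled half-lines issuing from a point $o$. Let $M_n^{[k]}$ be the number of closed self-avoiding roads which avoid $o$ and cross this river $2n$ times, up to homeomorphism.

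\begin{theorem} \label{thm:Arms}
For every $k\geq2$, $\ \lim_{n\to\infty}\bigl(M_n^{[k]}\bigr)^{1/n}=R$.
\end{theorem}

The proof uses mirrors drawn directly on the meander, and a class of objects which is stable under reflection.

\begin{definition}
{\rm (Networks).} A network of type $(k,l)$, with $k,l\geq1$, is a map on the sphere whose edges are colored river or road, with the following data.
\begin{itemize}
\item There are two marked vertices $o\neq\infty$, and a marked corner at $o$. The vertex $o$ has $k$ river and $l$ road half-edges. Every other vertex is a crossing of the two colors.
\item There is an ownership in which each face not incident to $\infty$ owns one edge of each color.
\end{itemize}
Let $Z^\Delta_{k,l}$ be the sum of $t^{\#\mathrm{crossings}}$ over the networks of type $(k,l)$ with $\deg\infty\leq\Delta$. The type is good if $Z^\Delta_{k,l}<\infty$ for all $\Delta$ and all $t<R^{-1/2}$.
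\end{definition}

\begin{lemma} \label{lemma:Even}
If $k$ and $l$ are even, then $(k,l)$ is good.
\end{lemma}

{\bf Proof.} Every monochromatic cycle passes through $\infty$. Otherwise take, say, a road cycle bounding a minimal closed disk which avoids $\infty$. A road strand inside this disk would be closed or have both ends at $o$, contradicting minimality. So the interior contains no vertex and its river edges are chords. It then has more faces than river edges, although each of these faces must own one.

Each color thus forms a connected graph with even degrees, which contains all the vertices. Consequently the edges dual to either color form a forest. An orientation of a forest is determined by its out-degrees, and these are prescribed except at the at most $\Delta$ faces incident to $\infty$. So a colored map with $m$ crossings has polynomially many ownerships.

Inside two small disks around $o$ and $\infty$, pair up the river half-edges without crossings, so as to obtain as few closed curves as possible. The result is a single curve, since two distinct curves adjacent in one of the disks could be merged. Do the same for the road. For $m\geq1$ we obtain a meander with $m+O(1)$ crossings.

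The colored map is recovered from this meander, the two boundary circles and a bounded amount of information. Each circle meets the meander in $O(1)$ points, so there are polynomially many choices for the circles. Hence the number of networks with $m$ crossings is at most $R^{m/2+o(m)}$.
\qed

\medskip

Assume now that $k+l\geq4$. A \emph{ray} starts from a corner at $o$ and proceeds as follows. Suppose that it has entered a face which is not incident to $\infty$. The two owned edges divide the corners of this face into two groups. The ray leaves through a uniformly chosen corner in the group which does not contain its entry corner. At a crossing, it continues through the opposite corner. Once it enters a face incident to $\infty$, it ends at a uniformly chosen corner of that face at $\infty$.

\begin{lemma} \label{lemma:Rays}
A ray never returns to a vertex or a face, and so it reaches $\infty$. If the initial corners of two rays are separated by at least two half-edges on each side, then the rays share no face and no crossing.
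\end{lemma}

{\bf Proof.} Consider a simple closed curve which passes alternately through distinct faces and distinct vertices other than $\infty$. Let $U$ be its side not containing $\infty$. For a vertex $v$ on the curve, let $d(v)$ be the number of its half-edges in $U$. For a face $f$ on the curve, let $e(f)$ be the number of its owned edges in $U$.

Suppose that the curve has $V_0$ vertices, and that $U$ contains $V_1$ further vertices, $E_1$ edges and $F_1$ whole faces. Euler's formula, the count of half-edges and the count of owned edges give
\be
V_0+V_1-E_1+F_1=1,\qquad 2E_1=\sum_{v\text{ inside}}\deg v+\sum_vd(v),\qquad E_1=2F_1+\sum_fe(f).
\ee
All vertices inside $U$ have degree at least four, so
\be \label{GB}
\sum_v\bigl(2-d(v)\bigr)+\sum_f\bigl(2-2e(f)\bigr)=4+\sum_{v\text{ inside}}(\deg v-4)\ \geq\ 4 .
\ee
Every term on the left is at most $2$. The terms vanish where the curve follows a ray.

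The first return of a ray would produce a curve with only one non-zero term. For two rays, follow the second until it first meets the first, and close the curve along the first. The term at $o$ is at most $0$, and only the term at the meeting point can be positive. Both situations contradict \eqref{GB}.
\qed

\begin{lemma} \label{lemma:Reflect}
If $k+l=j+j'$ with $j,j'\geq2$, then $\ Z^\Delta_{k,l}\leq(2\Delta)^2\bigl(Z^{2\Delta}_{j,j}\,Z^{2\Delta}_{j',j'}\bigr)^{1/2}$.
\end{lemma}

{\bf Proof.} Draw independent rays from the marked corner and from the $j$-th corner after it. By Lemma \ref{lemma:Rays} they cut the network into two disks $A$ and $B$, with $j$ and $j'$ half-edges at $o$. Give a piece the weight $t$ per interior crossing and $t^{1/2}$ per crossing on the rays.

The \emph{boundary state} of a piece lists the following data along each ray. At each crossing, it lists the color of the first of the two edges which lie in the piece. At each face except the last, it lists the color of the owned edge which lies in the piece. Let $B^*$ be the mirror image of $B$, with river and road exchanged. Then $A$ and $B^*$ have the same boundary state.

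For a non-final face $f$ of a ray, let $d_f(A)$ count the corners in $A$ which belong to the group of the exit corner, the exit corner itself excluded. The exit has probability $1/(1+d_f(A)+d_f(B^*))$. Let $F_\tau(x)$ be the weighted sum of $x^{d(A)}$ over all pieces $A$ with boundary state $\tau$ which arise in this way. Define $G_\tau(x)$ likewise from the pieces $B^*$. Bounding the probabilities of the two final choices by $1$ and integrating as in \eqref{Hilbert}, we get
\be
Z^\Delta_{k,l}\ \leq\ \sum_\tau\int F_\tau G_\tau\,dx\ \leq\ \Bigl(\sum_\tau\int F_\tau^2\,dx\Bigr)^{1/2}\Bigl(\sum_\tau\int G_\tau^2\,dx\Bigr)^{1/2}.
\ee

If $A_1$ and $A_2$ have the same boundary state, glue $A_1$ to $A_2^*$. All faces are disks, the colors alternate at the glued crossings, and each non-final glued face owns one edge of each color. We obtain a network of type $(j,j)$ with $\deg\infty\leq2\Delta$, together with two rays. These data determine $A_1$ and $A_2$. The probability of the two rays is at least $(2\Delta)^{-2}\int x^{d(A_1)+d(A_2)}dx$. Therefore $\sum_\tau\int F_\tau^2\,dx\leq(2\Delta)^2Z_{j,j}^{2\Delta}$. The same argument applies to $G_\tau$.
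\qed

\medskip

{\bf Proof of Theorem \ref{thm:Arms}.} Roads which meet only one arm give $M_n^{[k]}\geq M_n$.

For the upper bound, choose an arm which is crossed. Stretch the road from the first crossing on this arm, along its left bank, until the road touches $o$. Stretch it from the last crossing, along the right bank, until it touches $\infty$. Each color now cuts the sphere into disks which touch $\infty$, and the edges of the other color are chords of these disks. As in Lemma \ref{lemma:Own}, orient each dual tree towards a face at $\infty$. This gives a network of type $(k,2)$ with $\deg\infty=k+2$, and each network arises a bounded number of times.

It remains to see that $(k,2)$ is good. For even $k$ this is Lemma \ref{lemma:Even}. Let $k\geq3$ be odd. Lemma \ref{lemma:Reflect} with $(j,j')=(2,2k-2)$, together with Lemma \ref{lemma:Even}, shows that $(k,k)$ is good. Lemma \ref{lemma:Reflect} with $(j,j')=(2,k)$ then shows that $(k,2)$ is good.
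\qed

\section{Applications and examples} \label{sec:Applications}

\subsection{A variational bound on the growth constant}

By Theorem \ref{thm:RP}, a vector on which $E$ is negative proves that $R\geq t^{-2}$. This is a matrix analogue of the positivity criterion for hard-core gases \cite{ScottSokal}. We use matrix product states \cite{FNW} as trial vectors.

Let $A=(A_{00},A_{01},A_{10},A_{11})$ be real square matrices of a fixed size. For a word $u=u_1\dotsb u_\ell$, let $\psi_A(u)$ be the $(1,1)$ entry of $A_{u_1}\dotsb A_{u_\ell}$. Set
\begin{align}
\Lambda_{ab}(A)&=A_{ab}+t\,A_{a0}\,A_{00}\,(1-tA_{00}^2)^{-1}A_{0b},\\
\Phi(A,A')&=\sum_{a,b}\Bigl(A_{ab}\otimes A'_{ab}-t\,\Lambda_{ab}(A)\otimes\Lambda_{\bar a\bar b}(A')\Bigr),\\
K(A,A')&=\bigl[(1-\Phi(A,A'))^{-1}\bigr]_{11,11}-1 .
\end{align}
Call $A$ \emph{regular} if $1-tA_{00}^2$ and $1-\Phi(A,A)$ are invertible.

\begin{proposition} \label{prop:MPS}
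If $t<R^{-1/2}$, then $K(A,A)\geq0$ for every $A$ in the connected component of $0$ in the regular set.
\end{proposition}

{\bf Proof.} For small $A$, the matrix $\Lambda_{ab}$ is the sum over odd $\ell$ of $t^{(\ell-1)/2}$ times the product of matrices along $w_\ell(a,b)$. Expanding in powers of $\Phi$ gives, near the origin,
\be
K(A,A')=\sum_{u,v}E(u,v)\,\psi_A(u)\,\psi_{A'}(v).
\ee
At a regular point write $K(A+X,A+Y)=\sum K_{\alpha\beta}(A)X^\alpha Y^\beta$, where $\alpha,\beta$ are multi-indices. The matrix $(K_{\alpha\beta}(0))$ is positive by Theorem \ref{thm:RP}, because each Taylor coefficient of $\psi_X$ has finite support.

The set of regular $A$ for which $(K_{\alpha\beta}(A))$ is positive is relatively closed, by continuity. It is also open. Indeed, re-expanding at a nearby point gives coefficients $\sum c_{\alpha\alpha'}c_{\beta\beta'}K_{\alpha'\beta'}(A)$, with real $c$ and absolutely convergent sums. So this set contains the whole component, and $K(A,A)$ is a diagonal entry of a positive matrix.
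\qed

\begin{theorem} \label{thm:12}
$R\geq0.2886^{-2}>12$.
\end{theorem}

{\bf Proof.} Let $t=0.2886$. We construct a path of regular points from $0$ to a point where $K(A,A)<0$.

\emph{The trial family.} For $1\leq D\leq2$, $0\leq q\leq1$ and $0\leq c\leq1/\sqrt5$, put
\be
p=\sqrt{\frac{D-1}{tD}},\qquad r=tpD=\sqrt{tD(D-1)},\qquad m=tD(2D-1),\qquad\lambda=r(1+q^2)+tc^2 .
\ee
Then $D=1/(1-tp^2)$. In terms of the $3\times3$ matrix units $e_{ij}$, the matrices $A_{ab}$ and the resulting $\Lambda_{ab}$ are
\be
\begin{aligned}
A_{00}&=pe_{11}+e_{23}, &\qquad\Lambda_{00}&=pDe_{11}+e_{23},\\
A_{10}&=qe_{11}+ce_{12}+\tfrac c2e_{31}, &\Lambda_{10}&=qDe_{11}+ce_{12}+\tfrac{cD}2e_{31},\\
A_{01}&=qe_{11}+\tfrac c2e_{12}+ce_{31}, &\Lambda_{01}&=qDe_{11}+\tfrac{cD}2e_{12}+ce_{31},\\
A_{11}&=re_{11}+te_{23}, &\Lambda_{11}&=\lambda e_{11}+\tfrac{rqc}2(e_{12}+e_{31})+te_{23}+\tfrac{rc^2}4e_{32}.
\end{aligned}
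\ee
Let $a=1-tD+\frac12(1-m)$. Up to exchanging the two tensor factors, the non-zero entries of $\Phi(A,A)$ are the following.
\be
\begin{array}{l|l@{\qquad}l|l}
11\to11 & p^2-r^2-2trc^2+2q^2(1-m) & 21\to32,\ 32\to13 & -trqc/2\\
11\to21,\ 31\to11 & qca & 32\to23 & -trc^2/4\\
11\to22,\ 33\to11 & c^2(\frac54-tD) & 31\to12 & c^2(1-t-tD^2/4)\\
22\to33 & 1-t^2 & 31\to21 & -c^2r^2/4\\
21\to31 & p-t\lambda & &
\end{array}
\ee
Throughout the range, $p<1.317$ and $r<0.76$. Consider the block indexed by the eight states other than $11$, and take absolute values of its entries. It strictly decreases each coordinate of the vector equal to $2$ on the states $12,21$ and to $1$ elsewhere. So this block has spectral radius less than $1$.

Let $\varphi$ be the total weight of the paths from $11$ to their first return to $11$. Then $A$ is regular when $\varphi\neq1$, and $K(A,A)=\varphi/(1-\varphi)$. Summing geometric series,
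\be
\varphi=\varphi_0+2q^2\Bigl(1-m+\frac{c^2a^2b}{1-b\eta}\Bigr),\qquad\varphi_0=p^2-r^2-2trc^2+(1-t^2)\,c^4\bigl(\tfrac54-tD\bigr)^2,
\ee
where
\be
b=p-t\lambda+\frac{(trqc/2)^2}{1+trc^2/4},\qquad\eta=c^2\Bigl(1-t-\frac m4\Bigr).
\ee
Here $b$ is the weight of going from $21$ to $\{31,13\}$, and $\eta$ is that of going from $31$ to $\{21,12\}$. At $D=\frac{13}8$, $q=0$ and $c^2=\frac15$, the values to six decimals are
\be \label{Values}
\begin{gathered}
p^2=1.332694,\quad r=0.541396,\quad m=1.055194,\quad a=0.503428,\quad b=0.981519,\quad\eta=0.089520,\\
\varphi_0=0.999453,\qquad\frac{c^2a^2b}{1-b\eta}=0.054544 .
\end{gathered}
\ee

\emph{The path.} We keep $\varphi<1$ and end with $\varphi<0$.
\begin{enumerate}
\item Go along a straight segment from $A=0$ to the point $D=1$, $q=c=0$. On this segment $A_{00}$ and $\Phi$ are nilpotent. Then increase $c^2$ to $\frac15$, where it stays from now on. Meanwhile $\varphi<0.04$.
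\item Increase $D$ to $\frac{13}8$, with $q=0$. For $D\leq1.3$ we have $\varphi<p^2+0.04<0.85$. For $D\geq1.3$ we have $r>0.33$, and
\begin{equation*}
\frac{d\varphi_0}{dD}=\frac1{tD^2}-t(2D-1)\Bigl(1+\frac{tc^2}r\Bigr)-2t(1-t^2)c^4\bigl(\tfrac54-tD\bigr)>1.31-0.77-0.02>0 .
\end{equation*}
So $\varphi<1$ by \eqref{Values}.
\item Increase $q$ to $1$. The quantity $b$ decreases and stays positive. The coefficient of $2q^2$ in $\varphi$ is therefore at most $-0.05519+0.05455<0$, and $\varphi\leq\varphi_0<1$.
\item Increase $D$ to $2$, with $q=1$. Here $a$ and $\eta$ decrease and stay positive, and $0<b<p(1-2t^2D)<0.97$. Hence $\varphi\leq\varphi_0+2(1.05455-m)$. This bound is less than $1$ at $D=\frac{13}8$. Its derivative is at most $1/(tD^2)-2t(4D-1)<0$. At $D=2$ it is less than $1.16-1.35<0$.
\end{enumerate}
At the end of the path $K(A,A)<0$. Proposition \ref{prop:MPS} gives $t\geq R^{-1/2}$.
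\qed

\subsection{Sturm meanders of index at most three}

A meander is a \emph{Sturm meander} if its poles are bigons and $h\geq0$ at all crossings other than the root. The first condition says that, in the horizontal picture, the road meets the leftmost crossing first and the rightmost crossing last. The \emph{index} is the maximum of $h$. These meanders encode the global attractors of scalar parabolic equations, and the index is the dimension of the attractor \cite{FuscoRocha,FRplanar}. Attractors of dimension three are studied, and small cases listed, in \cite{FR3}.

Let $s_n$ be the number of Sturm meanders of index at most three with $2n+1$ crossings besides the root.

\begin{theorem} \label{thm:Sturm}
The number $s_n$ counts the $n$-step walks in $\mathbb N^2$ from the origin to the origin with steps in
\be
\{(-2,0)\}\ \cup\ \{(k,2j-k):\ j,k\geq0\}.
\ee
Let $z=1.0898\ldots$ be the positive root of $z^4+2z^3=4$. There is $\kappa>0$ such that $s_n\sim\kappa\,\mu^nn^{-\alpha}$, where
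\be
\mu=\frac{(z+1)^2(z+2)^2}4=10.424\ldots,\qquad\alpha=1+\frac{\pi}{\arccos\frac{z+2}{3z+4}}=3.775\ldots
\ee
The exponent $\alpha$ is irrational, and $\sum_ns_nx^n$ is not D-finite.
\end{theorem}

The first values are $s_0,\dotsc,s_4=1,1,2,7,31$. The reason for the solution is that the parity conditions on faces disappear.

\begin{lemma} \label{lemma:Contract}
For $n\geq1$, $s_n$ counts the plane bipolar orientations with $V$ vertices and $2n+1-V$ edges, for any $V$, whose non-zero in-degrees and out-degrees are all odd.
\end{lemma}

{\bf Proof.} Take the odd orientation of a meander counted by $s_n$. Its poles have degree one, and $h=0$ on their edges. By Lemma \ref{lemma:Center}, every other vertex has center $\frac12$ or $\frac52$. One of its two groups of edges is then a single edge, with $h=0$ or $h=3$ respectively. The other group has values in $\{1,2\}$. So the edges with $h\in\{0,3\}$ form a perfect matching. Each of them is the only edge leaving its tail and the only edge entering its head. Contracting them gives an orientation as in the statement.

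Conversely, start from such an orientation. Split each vertex into two, one carrying the incoming edges and one the outgoing edges, and join them by a new edge. The sides of inner faces now read old, new, \ldots, old. The boundaries read new, old, \ldots, new. The result is odd, and its poles have degree one.

It remains to find $h$. The two faces of $G$ along the root edge have center $-\frac12$, so both boundaries have values $0,1,0,\dotsc,0$. Suppose that an inner face has an old edge with $h\in\{1,2\}$. By Lemma \ref{lemma:Center} its center is $\frac32$. Then all its old edges have values in $\{1,2\}$, and all its new edges have values in $\{0,3\}$. Every inner face can be reached from the outer face by crossing old edges, so this holds everywhere. The meander is thus counted by $s_n$, and the two constructions are mutually inverse.
\qed

\medskip

{\bf Proof of Theorem \ref{thm:Sturm}.} \emph{Walks.} Kenyon, Miller, Sheffield and Wilson \cite{KMSW} give a bijection between plane bipolar orientations with boundary lengths $a+1$, $b+1$ and walks in $\mathbb N^2$ from $(0,a)$ to $(b,0)$. Each vertex other than a pole gives a step $(1,-1)$. Each inner face with sides of lengths $i+1$, $j+1$ gives a face step $(-i,j)$. There is one step fewer than there are edges.

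Apply this bijection to the dual of an orientation from Lemma \ref{lemma:Contract}. This dual has $V-2$ inner faces, and its only constraint is that all $a,b,i,j$ are even. Add a first step $(0,a)$ and a last step $(-b,0)$. We obtain exactly the closed walks from the origin with $V\geq2$ face steps $(-2i,2j)$ and $2n+2-2V$ steps $(1,-1)$. Since the horizontal displacement vanishes, $V+\sum i=n+1$.

Replace each face step $(-2i,2j)$, together with the maximal run of $k$ steps $(1,-1)$ following it, by $i$ steps $(-2,0)$ and one step $(k,2j-k)$. This is reversible and preserves the condition of staying in $\mathbb N^2$. The new walk has $n+1$ steps. Its last step has the form $(k,2j-k)$ and reaches the origin, so it is $(0,0)$. Deleting it gives the walks of the statement.

\emph{Asymptotics.} We follow the method of \cite{BRS}, which was applied to other bipolar orientations in \cite{FNS}. Give a step $(X,Y)$ the weight $x^Xy^Y$, where $y^2=1/(z+1)$ and $x/y=2/(z+2)$. Using $z^3(z+2)=4$, the total weight is $\mu$. After normalization, the step $(-2,0)$ has probability $1/(z+1)$. Otherwise $k$ and $j$ are independent geometric variables with means $2/z$ and $1/z$. Therefore
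\be
\mathbb EX=\mathbb EY=0,\qquad\mathbb EX^2=\mathbb EY^2=\frac{6z+8}{z(z+1)},\qquad\mathbb EXY=-\frac{2z+4}{z(z+1)} .
\ee
The correlation is $-\cos\theta$, with $\cos\theta=(z+2)/(3z+4)$. Every closed $n$-step walk has probability $\mu^{-n}$.

We use the local limit theorem of Denisov and Wachtel \cite[Theorem 6]{DW}, in the following form. Take a centered, strongly aperiodic walk on a planar lattice, with all moments finite and correlation $-\cos\theta\in(-1,1)$. Suppose that the walk and its reversal can both go from the origin arbitrarily deep into the quadrant without leaving it. Then the probability of returning to the origin at time $n$ without leaving the quadrant is asymptotic to $\kappa n^{-1-\pi/\theta}$, with $\kappa>0$.

Our steps have exponential tails, include $(0,0)$, and generate the lattice on which $X+Y$ is even. The step $(1,1)$, and the reversed steps $(2,0)$ and $(-1,1)$, lead deep into the quadrant. The asymptotic formula follows.

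\emph{Irrationality.} If $\theta/\pi$ were rational, all conjugates of $\cos\theta$ would be real. So would all conjugates of $z=(2-4\cos\theta)/(3\cos\theta-1)$. But $z^4+2z^3-4$ is irreducible, since it is irreducible modulo $3$, and it has only two real roots. Hence $\alpha$ is irrational. An integer sequence asymptotic to $\kappa\mu^nn^{-\alpha}$, with $\kappa>0$ and $\alpha$ irrational, does not have a D-finite generating function \cite[Theorem 3]{BRS}.
\qed

\section*{Conclusion}

The sum of Gaussian expectation values \eqref{BC} counts bipolar orientations subject to local parity conditions, and this model is reflection positive. There is no conflict with the negative central charge predicted in \cite{DGG}. The mirrors are not arbitrary curves, and the reflection exchanges the two colors.

Three questions remain open. The first is the case $k=1$ of Theorem \ref{thm:Arms}, which is the conjecture that semi-meanders and meanders have the same growth per crossing \cite{ArchStat}. It corresponds to networks of type $(1,2)$, one half-edge short of what Lemma \ref{lemma:Reflect} requires. The second is whether $R^{-1/2}$ is exactly the value of $t$ at which $E$ stops being positive. We have proved one inequality, and $3\times3$ matrices already bring it within about two percent of the numerical value of $R$. The third is the exponent. Our solution at index three uses the disappearance of the conditions on faces, and we know of no such simplification at higher index.

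\end{document}
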